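\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[bookmarks=false]{hyperref}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem*{Question}{Question}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GaL}{\operatorname{\Gamma L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\fix}{\operatorname{fix}}
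\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}

\title{Class numbers of linear groups\\and the non-coprime $k(GV)$-problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle

\begin{abstract}
We prove that a completely reducible group $G$ of linear transformations of a finite vector space $V$ has at most $|V|-1$ conjugacy classes, and that only $\GL(1,q)$ and $\GL(2,q)$ attain this bound. No assumption is made on the order of $G$. The best general bound previously known to us is $|V|^{10}$, due to Liebeck and Pyber.

In the second part we show that the affine group $GV$ has at most $c^n|V|$ conjugacy classes, where $n=\dim V$ and $c$ is an absolute constant. Both results belong to the non-coprime form of the $k(GV)$-problem, which originates in Brauer's $k(B)$-conjecture. As an application we bound the number of characters and the size of the Cartan matrix of a block with constrained fusion system $\cF$ in terms of $O_p(\cF)$ alone. The proofs use the classification of the finite simple groups.
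\end{abstract}

\tableofcontents

\section{Introduction}
Let $B$ be a $p$-block of a finite group with defect group $D$ and fusion system $\cF$. We write $k(B)$ and $l(B)$ for the numbers of irreducible ordinary and Brauer characters of $B$. The number of conjugacy classes of a finite group $G$ is $k(G)$.

Brauer conjectured that $k(B)\le|D|$. Sambale \cite{Sambale} proved this for several families of small defect groups by computing the Cartan matrices of major subsections. His arguments run through the possible groups of automorphisms, whose class numbers govern the size of these matrices. For a general block the relevant groups are the $\Out_\cF(Q)$, where $Q\le D$ is centric and radical. Such a group acts faithfully and completely reducibly on the sum of the composition factors of $Q/\Phi(Q)$, but its order is divisible by $p$ unless $Q=D$.

For $p$-solvable groups Nagao \cite{Nagao} reduced Brauer's conjecture to the \emph{$k(GV)$-problem}: if a $p'$-group $G$ acts faithfully on an $\FF_p$-space $V$, then $k(GV)\le|V|$. This is now a theorem (see \cite{GMRS,Schmid}), and it implies $k(G)<|V|$. If $G$ is only completely reducible, the first inequality fails, as $GV=S_4$ shows. For the second inequality one is left with the following question.

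\begin{Question}
Is $k(G)<|V|$ for every completely reducible subgroup $G\le\GL(V)$?
\end{Question}

Some hypothesis is needed, since $\GL(2m,q)$ has abelian subgroups of order $q^{m^2}$. Kov\'acs and Robinson \cite{KR} conjectured a bound which is polynomial in $|V|$, and Liebeck and Pyber \cite{LP} proved $k(G)\le|V|^{10}$. Guralnick and Tiep \cite{GT} studied $k(GV)$ for almost quasisimple groups. Guralnick and Mar\'oti \cite{GM} obtained linear bounds for $k(G)$ and $k(GV)$ under further hypotheses. We answer the question in general.

\begin{Theorem}\label{main}
Let $V\ne0$ be a finite vector space and let $G\le\GL(V)$ be completely reducible. Then
\[k(G)\le|V|-1.\]
Equality holds if and only if $G$ is $\GL(1,q)$ or $\GL(2,q)$ in its natural action, for some prime power $q$.
\end{Theorem}

The bound leaves no room for the usual estimates. For instance, let $G\le\GL(1,q)\wr S_t$ induce the permutation group $P\ne1$. The inequality $k(G)\le k(N)k(G/N)$ for the base group $N$ gives $k(G)\le(q-1)^tk(P)$, which exceeds $q^t$ for large $q$. We replace it by a weighted average over the cosets of $N$ (Lemma~\ref{average}). The weights must work for all subgroups of $G/N$ at once, and for permutation groups they come from the AM--GM inequality. Classes fixed by outer elements were counted in related situations by Keller \cite{Keller}, and our weights play a role similar to that of Kn\"orr's generalized character \cite{Knoerr}. For primitive groups we let $G$ act on the projective space and use a theorem of Garzoni and Gill \cite{GG}. The $k(GV)$-theorem is not used.

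Our second result extends a bound of Kov\'acs and Robinson \cite{KR} from $p$-solvable groups to all groups.

\begin{Theorem}\label{affine}
There is an absolute constant $c$ such that $k(GV)\le c^n|V|$ whenever $V=\FF_p^n$ and $G\le\GL(V)$ is completely reducible.
\end{Theorem}

Direct powers of $S_4$ show that $c\ge\sqrt5/2$. We have not determined the best constant. The consequences for blocks are given in the last section.

\section{Upper bounds for class numbers}

Suppose that $y$ normalizes a group $N$. We denote by $k(Ny)$ the number of orbits of $N$ on the coset $Ny$ under conjugation. This is also the number of $y$-invariant classes of $N$, and the number of $y$-invariant characters in $\Irr(N)$. In particular $k(Ny)\le k(N)$, and $k(Ny)=|\C_N(y)|$ if $N$ is abelian. We write $k^*(X)$ for the largest class number of a subnormal subgroup of $X$. By Clifford's theorem, subnormal subgroups of completely reducible groups are completely reducible.

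\begin{Lemma}\label{basic}\hfill
\begin{enumerate}[(i)]
\item For $N\unlhd G$ we have $k(G)\le k(N)k(G/N)$ and $k(G)\le\sum_\chi k(G_\chi/N)$, where $\chi$ runs through representatives for the $G$-orbits on $\Irr(N)$. For $H\le G$ we have $k(G)\le|G:H|k(H)$.
\item If $y$ normalizes $N$ and $M\unlhd N$, then $k(Ny)\le k((N/M)y)\max_{z\in Ny}k(Mz)$.
\item If all projections of $L\le X_1\times\dots\times X_t$ are subnormal, then $k(L)\le k^*(X_1)\cdots k^*(X_t)$.
\item A permutation group of degree $t$ with $o$ orbits has at most $2^{t-o}$ classes.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (i) is due to Gallagher \cite{Gallagher}. In (ii), where $M$ is understood to be $y$-invariant, all $N$-orbits above a given orbit of $N/M$ meet one coset $Mz$. Part (iii) follows from (i) by passing to the kernels of the successive projections. By \cite{LP} a permutation group of degree $t$ has at most $2^{t-1}$ classes. Applying this orbit by orbit gives (iv).
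\end{proof}

The argument for (ii) also shows that a group $H$ acting on an abelian group $V$ satisfies
\begin{equation}\label{fixsum}
k(HV)\le\sum_{h}|\C_V(h)|,
\end{equation}
where $h$ runs through representatives for the classes of $H$.

\begin{Lemma}\label{average}
Let $N\unlhd G$, and let $\beta$ be a real function on $G/N$ such that $k(U)\le\frac{1}{|U|}\sum_{u\in U}\beta(u)$ for every subgroup $U\le G/N$. Then
\[k(G)\le\frac1{|G|}\sum_{x\in G}\beta(xN)\,k(Nx).\]
\end{Lemma}
\begin{proof}
Put $U_\chi:=G_\chi/N$. By Lemma~\ref{basic}(i),
\[k(G)\le\sum_{\chi\in\Irr(N)}\frac{|U_\chi|}{|G/N|}k(U_\chi)\le\frac{1}{|G/N|}\sum_{\chi\in\Irr(N)}\sum_{u\in U_\chi}\beta(u).\]
The coset $xN$ lies in $U_\chi$ for exactly $k(Nx)$ characters $\chi$.
\end{proof}

We need two weight functions. Let $\psi(e):=e\prod_{r\mid e}(1+1/r)$, where $r$ runs through the prime divisors of $e$. Then $\varphi(e)\psi(e)$ is the number of pairs generating a cyclic group of order $e$.

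\begin{Lemma}\label{weights}
The hypothesis of Lemma~\ref{average} holds in the following cases:
\begin{enumerate}[(i)]
\item $G/N$ is cyclic and $\beta(u)=\psi(|\langle u\rangle|)$.
\item $G/N\le S_t$ and $\beta(u)=2^{t-\fix(u)}$, where $\fix(u)$ is the number of fixed points of $u$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In (i) we have $\sum_{u\in U}\beta(u)=\sum_{e\mid|U|}\varphi(e)\psi(e)=|U|^2$. In (ii) let $U$ have $o$ orbits. The mean of $\fix$ on $U$ is $o$, so the geometric mean of $\beta$ on $U$ is $2^{t-o}$. The claim follows from Lemma~\ref{basic}(iv) and the AM--GM inequality.
\end{proof}

\section{Semilinear groups}

We first treat the groups which come close to the bound.

\begin{Lemma}\label{linear}
If $\SL(d,q)\le A\le\GL(d,q)$, then $k(A)\le q^d-1$. Equality holds if and only if $d\le2$ and $A=\GL(d,q)$.
\end{Lemma}
\begin{proof}
Let $c_d:=k(\GL(d,q))$. The classes of $\GL(d,q)$ correspond to the sequences $(u_1,u_2,\dots)$ of monic polynomials with non-zero constant term such that $\prod u_i^i$ has degree $d$. This product is the characteristic polynomial. Hence (cf.\ \cite{Macdonald})
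\[\sum_{d\ge0}c_dx^d=C_0,\qquad\text{where}\qquad C_m:=\prod_{i>m}\frac{1-x^i}{1-qx^i}.\]
The series $C_m$ have non-negative coefficients, and $(1-qx^{m+1})C_m-(1-qx^m)C_{m-1}=(1-qx)x^mC_m$. Summing over $m\ge1$ gives
\[\sum_{d\ge0}(q^d-c_d)x^d=\sum_{m\ge1}x^mC_m.\]
The term $m=d$ contributes $1$ to the coefficient of $x^d$. The other terms contribute nothing if $d\le2$, while the term $m=1$ contributes a positive number if $d\ge3$. This settles the case $A=\GL(d,q)$.

Now let $j:=|\GL(d,q):A|\ge2$, so that $d\ge2$ or the claim is trivial. Let $\nu$ be a character of $\FF_q^\times$ of order $e$. The number of $\chi\in\Irr(\GL(d,q))$ fixed by multiplication with $\nu\circ\det$ is the sum of the values $\nu(\det g)$ over all classes. By the description above, these sums have the generating function $\prod_{e\mid i}(1-x^i)/(1-qx^i)$. So there are $c_{d/e}$ fixed characters if $e\mid d$, and none otherwise. Since $\GL(d,q)/A$ is cyclic, Clifford theory yields
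\[k(A)=\frac1j\sum_{e\mid\gcd(j,d)}\varphi(e)\psi(e)c_{d/e}\le\frac{s^2-1}{j}+\frac{j^2-1}{j}(s-1)=(s-1)\Bigl(j+\frac sj\Bigr),\]
where $s:=q^{d/2}$. As $1<j<s$, the right-hand side is less than $s^2-1$.
\end{proof}

\begin{Proposition}\label{semilinear}
Let $G\le\GaL(d,q)$ and $A:=G\cap\GL(d,q)$. Let $\overline A$ be the image of $A$ in $\PGL(d,q)$.
\begin{enumerate}[(i)]
\item We have $k(G)\le(q-1)k(\overline A)$.
\item If $\SL(d,q)\le G$ (for example if $d=1$), then $k(G)\le q^d-1$. Equality holds only for $\GL(1,q)$, $\GL(2,q)$ and $\GaL(1,4)=\GL(2,2)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
For $x\in G$ let $e_x$ be the order of $xA$, and write $q=q_x^{e_x}$. Thus $x$ is linear over $\FF_{q_x}$. By Lemmas~\ref{average} and~\ref{weights},
\begin{equation}\label{galois}
k(G)\le\frac1{|G|}\sum_{x\in G}\psi(e_x)k(Ax).
\end{equation}
We have $\psi(e)\le e(e+1)/2\le2^e-1$, and therefore
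\begin{equation}\label{psi}
\psi(e_x)(q_x-1)\le q-1.
\end{equation}
Equality holds in \eqref{psi} only if $e_x=1$ or $q=4$.

Lemma~\ref{basic}(ii), applied to the group of scalars in $A$, gives $k(Ax)\le k(\overline A)(q_x-1)$. This proves (i). It also proves (ii) for $d=1$, since equality requires $A=\FF_q^\times$ and equality in \eqref{psi} for all $x$.

Let $d\ge2$ and $\SL(d,q)\le A$. The terms of \eqref{galois} with $x\in A$ are covered by Lemma~\ref{linear}, so let $x\notin A$. A class of $\GL(d,q)$ is $x$-invariant if and only if its rational canonical form has entries in $\FF_{q_x}$. Hence $\GL(d,q)$ has fewer than $q_x^d$ orbits on $\GL(d,q)x$. Each of them meets $Ax$ in at most $|\C_{\GL(d,q)/A}(x)|\le q_x-1$ orbits of $A$. By \eqref{psi},
\[\psi(e_x)k(Ax)\le(q-1)q^{d/2}<q^d-1.\qedhere\]
\end{proof}

\section{Primitive groups}

From now on all modules are regarded over the prime field. In this section $G\le\GL(V)$ is irreducible and primitive. We recall the usual structure theory (see for example \cite{KL,Schmid}).

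Let $\FF_q$ be a maximal subfield of $\operatorname{End}(V)$ normalized by $G$, where $q=p^f$. Then $V=\FF_q^d$ and $G\le\GaL(d,q)$. We define $A$ and $\overline A$ as in Proposition~\ref{semilinear}, and we put $Z:=A\cap\FF_q^\times$. If $N\le A$ is normal in $G$, then the algebra $\FF_q[N]$ is simple by primitivity, and its center is $\FF_q$ by maximality. So $V$ is a direct sum of isomorphic absolutely irreducible $\FF_qN$-modules. The group $A$ itself is absolutely irreducible. Note that $(d,q)\ne(2,2)$, because $\GL(2,2)$ normalizes $\FF_4$.

Put $\lambda:=4/5$ if $q\in\{4,8\}$, and $\lambda:=1$ otherwise. This number is chosen such that
\begin{equation}\label{lambda}
f(q-1)\lambda^2\le q^2/4.
\end{equation}

We will use the following result on permutation groups.

\begin{Proposition}[Garzoni--Gill \cite{GG}]\label{garzoni}
Let $Y$ be an almost simple primitive permutation group of degree $n$ with $k(Y)\ge n/2$. Then the socle of $Y$ is an alternating group, a group $\PSL(m,q_0)$, a Mathieu group, or one of
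\[\PSU(3,3),\quad\PSU(4,2),\quad\PSU(4,3),\quad\Sp(6,2),\quad\Sp(8,2),\quad\Omega^\pm(8,2).\]
\end{Proposition}

An almost simple group whose socle is a Mathieu group or one of the displayed groups has at most $100$ classes (see \cite{Atlas}).

\begin{Proposition}\label{primitive}
Assume that Theorem~\ref{main} holds for all vector spaces with fewer than $|V|$ elements. Then one of the following holds:
\begin{enumerate}[(a)]
\item $d=1$.
\item $d\ge2$ and $\SL(d,q)\le G$.
\item $(d,q)=(4,2)$ and $G\cong S_6$ or $G\cong A_7$.
\item $d\ge2$ and $k^*(\overline A)\le\lambda q^{d-1}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We assume that (a) and (b) fail. Let $X$ be subnormal in $\overline A$. We want to show
\begin{equation}\label{target}
k(X)\le\lambda q^{d-1}.
\end{equation}
Observe that $q^{d-2}\le\lambda q^{d-1}$. Let $\mu(m)$ be the largest class number of the image in $\PGL(m,q)$ of a completely reducible subgroup of $\GL(m,q)$. By hypothesis $\mu(m)<q^m$ for $m<d$. Dickson's list of the subgroups of $\PGL(2,q)$ gives
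\[\mu(2)\le q+\gcd(2,q-1).\]
Choose a minimal normal subgroup $\overline N=N/Z$ of $G/Z$ inside $\overline A$.

\textbf{Case 1:} $N$ is reducible over $\FF_q$.\\
Then $A$ preserves a decomposition $V=V_1\otimes V_2$, where $V_1$ is an absolutely irreducible $N$-module and $d_i:=\dim V_i\ge2$. The projections of $\overline A$ to $\PGL(d_i,q)$ are irreducible. So $k(X)\le\mu(d_1)\mu(d_2)$ by Lemma~\ref{basic}(iii).

If $d_1,d_2\ge3$, this is at most $q^{d-3}$. If $\{d_1,d_2\}=\{2,m\}$ with $m\ge3$, then \eqref{target} follows from $\mu(2)\le\lambda q^2$. If $d_1=d_2=2$, then $q\ne2$, because $\overline N$ is characteristically simple and $\GL(2,2)$ is not. For $q\ge3$ we have $\mu(2)^2\le\lambda q^3$.

In the remaining cases $N$ is absolutely irreducible.

\textbf{Case 2:} $\overline N$ is abelian.\\
Then $|\overline N|=d^2$, and $d$ is a power of a prime dividing $q-1$. The group $\overline A/\overline N$ acts faithfully on $\overline N$ and preserves the commutator form. Since $\overline N$ is a chief factor of $G$, the group $H:=X\overline N/\overline N$ is completely reducible on $\overline N$. In particular $X\cap\overline N$ is a direct summand, and Lemma~\ref{basic}(i) yields
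\[k(X)\le k((X\cap\overline N)\rtimes H)\le k(\overline N\rtimes H).\]
As $d^2<q^d$, we have $k(H)<d^2$ by hypothesis. Now \eqref{fixsum} gives $k(X)\le d^2+(d^2-2)d^2/2=d^4/2$. This implies \eqref{target} for $d\ge5$: we have $q>d$ if $d$ is prime, $2048\le3^7$ if $d=8$, and $d^4/2\le\frac45\cdot3^{d-1}$ if $d\ge9$.

If $d=2$, then $k(X)\le5$. This suffices for $q\ge5$, while $q=3$ leads to (b). If $d=3$, then $H$ is one of the subgroups $1$, $C_2$, $C_4$, $Q_8$, $\SL(2,3)$ of $\Sp(2,3)$. The values of $k(\overline N\rtimes H)$ are $9$, $6$, $6$, $6$, $10$, and $10\le\lambda q^2$ as $q\ge4$.

Let $d=4$, so that $H\le\Sp(4,2)\cong S_6$. If $H$ is reducible, its constituents have dimension at most $2$, and Lemma~\ref{basic}(i) gives $k(\overline N\rtimes H)\le k(S_4)^2=25$. If $H$ is irreducible, it is a subgroup of $S_3\wr C_2$ of order divisible by $9$, or it is isomorphic to $C_5$, $D_{10}$, $C_5\rtimes C_4$, $A_5$, $S_5$, $A_6$ or $S_6$. Adding the class numbers of the vector stabilizers gives at most $20$ in the first case and at most $21$ in the others. Thus $k(X)\le25<q^3$, and $\lambda=1$ since $q$ is odd.

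\textbf{Case 3:} $\overline N$ is a product of $e\ge2$ non-abelian simple groups.\\
Then $V$ is a tensor product of $e$ absolutely irreducible modules of a common dimension $m$, and $A$ permutes the factors. By Lemma~\ref{basic} we have $k(X)\le2^{e-1}\mu(m)^e$.

If $m\ge3$, this is at most $q^{e-1+em}\le q^{d-2}$. If $m=2$, then $q\ge4$ and $2\mu(2)\le q^2$. For $e\ge3$ we get $k(X)\le q^{2e}\le q^{d-2}$. For $e=2$ we have $2\mu(2)^2\le\lambda q^3$; at $q=4$ this reads $50\le51.2$.

\textbf{Case 4:} $S:=\overline N$ is non-abelian simple.\\
Then $\overline A$ is almost simple, and we may assume $S\le X$. Let $X_0$ be the stabilizer in $X$ of a point of the projective space. It does not contain $S$. Put $Y:=SX_0$, and let $M$ be a maximal subgroup of $Y$ containing $X_0$. Then $Y$ acts faithfully and primitively on the $n:=|Y:M|$ cosets of $M$. If $k(Y)<n/2$, then
\[k(X)\le|X:Y|k(Y)<\frac{|X:X_0|}{2}<\frac{q^d}{2(q-1)}\le\lambda q^{d-1}.\]
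By Proposition~\ref{garzoni} we may therefore assume that $k(X)\le100$, or that $S$ is alternating or linear.

Suppose first that $k(X)>100$. We use the lower bounds for projective degrees in \cite[Section~5.3]{KL}. If $S=A_m$, then $m\ge13$ and $d\ge m-2$. Moreover $k(X)$ is at most the number of partitions of $m$, which is at most $2^{m-4}\le q^{d-2}$.

Let $S=\PSL(m,q_0)$, and let $e$ be the order of the image of $X$ in the group of field automorphisms. By Lemma~\ref{linear} and $k(\PGL(2,q_0))\le q_0+2$,
\begin{equation}\label{psl}
k(X)\le e(q_0+2)\quad\text{if }m=2,\qquad k(X)\le2eq_0^m\quad\text{if }m\ge3.
\end{equation}
Assume $p\nmid q_0$. If $m=2$, then $k(X)>100$ forces $q_0\ge32$, and $d\ge(q_0-1)/2$. If $m\ge3$, then $k(X)>100$ excludes $\PSL(3,q_0)$ for $q_0\le4$ and $\PSL(4,q_0)$ for $q_0\le3$. Hence $d\ge q_0^{m-1}-1\ge15$. In both cases \eqref{psl} gives $k(X)\le2^{d-2}$.

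Now assume $p\mid q_0$. Let $j$ be the number of non-trivial factors in Steinberg's tensor product decomposition of $V$. Then $d\ge m^j$. A field automorphism which preserves $V$, possibly up to duality, permutes these factors semiregularly. This applies to the field automorphisms involved in $X$ and to the $q$-th power map. Consequently $e\le j$ and $q_0\le q^j$. We distinguish the following possibilities.
\begin{itemize}
\item $j\ge2$. We have $2jq^{jm}\le\lambda q^{m^j-1}$ for $m\ge3$. For $m=2$ we have $j(q^j+2)\le\lambda q^{2^j-1}$ unless $j=q=2$, where $k(X)\le12$.
\item $j=1$ and $d>m$. If $m=2$, then $q\ge4$ and $q+2\le\lambda q^2$. If $m\ge3$, then $d\ge m+2$ and $2q^m\le\lambda q^{m+1}$.
\item $d=m$. Then $X\le\PGL(m,q_0)$, and $q\ge q_0^2$ because (b) fails. We have $q_0+2\le\lambda q$ for $m=2$, and $q_0^m\le\lambda q^{m-1}$ for $m\ge3$.
\end{itemize}
Thus \eqref{target} holds whenever $k(X)>100$.

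It remains to consider $k(X)\le100$, where we may assume $q^{d-1}<125$. If $d=2$, then by Dickson's list either $X\cong A_5$ and $q\ge9$, or $X\le\PGL(2,q_0)$ with $4\le q_0\le\sqrt q$. In both cases \eqref{target} holds. For $d\ge3$ the absolutely irreducible quasisimple subgroups of $\GL(d,q)$ are known (see \cite{BHR}). Apart from $\SL(d,q)$ there are none for $(d,q)=(3,2)$, $(3,3)$, $(5,2)$, $(7,2)$. In the other cases the largest possible value of $k(X)$ is as follows (see \cite{Atlas}).
\[\begin{array}{c|ccccccc}
(d,q)&(3,4)&(3,q),\ 5\le q\le11&(4,2)&(4,3)&(4,4)&(5,3)&(6,2)\\\hline
X&A_6&\PSU(3,3)&S_6&\PSU(4,2).2&\Sp(4,4)&\PSU(4,2).2&\Sp(6,2)\\
k(X)&7&14&11&25&27&25&30\\
\lambda q^{d-1}&12.8&\ge25&8&27&51.2&81&32
\end{array}\]
Only $(d,q)=(4,2)$ is left. Here $X$ is $A_5$, $S_5$, $A_6$, $S_6$ or $A_7$, with $5$, $7$, $7$, $11$ or $9$ classes. So either \eqref{target} or (c) holds.
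\end{proof}

\section{Imprimitive groups}

The next lemma says that an element which permutes several copies of a primitive group fixes few classes. The factor $2^{-\ell}$ is exactly what the weights of Lemma~\ref{weights}(ii) require.

\begin{Lemma}\label{cycle}
Let $H\le\GL(W)$ be irreducible and primitive with $|W|\ge3$. Assume that Theorem~\ref{main} holds for all vector spaces with fewer than $|W|$ elements. Let $\ell\ge2$, and let $L\le H^\ell$ have subnormal projections. If $y\in H\wr S_\ell$ normalizes $L$ and induces an $\ell$-cycle, then
\[k(Ly)\le(|W|/2)^\ell.\]
\end{Lemma}
\begin{proof}
For a factor $M=M_1/M_2$ of a normal series of $H$ put $L_M:=(L\cap M_1^\ell)/(L\cap M_2^\ell)$. This is a subgroup of $M^\ell$ with subnormal projections. By Lemma~\ref{basic}(ii), $k(Ly)$ is at most the product of the numbers $\max_{z\in Ly}k(L_Mz)$. We have three bounds for these numbers.
\begin{itemize}
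\item If $M$ is abelian, then $\C_{L_M}(z)$ embeds in the first coordinate. So $k(L_Mz)\le|M|$.
\item If $M$ is non-abelian simple, then $L_M$ is trivial or a direct product of copies of $M$ which $z$ permutes transitively. So $k(L_Mz)\le k(M)$.
\item In general $k(L_Mz)\le k^*(M)^\ell$ by Lemma~\ref{basic}(iii).
\end{itemize}
We apply Proposition~\ref{primitive} to $H$ and use its notation. In case (d) the series $H\ge A\ge Z\ge1$ and \eqref{lambda} give
\[k(Ly)\le f(q-1)(\lambda q^{d-1})^\ell\le(q/2)^2q^{(d-1)\ell}\le(q^d/2)^\ell.\]
In case (c) we get $k(Ly)\le14<8^2$.

Consider case (b) with $(d,q)\ne(2,3)$, and put $g:=\gcd(d,q-1)$. Then
\[k(Ly)\le f(q-1)\,g\,k(\PSL(d,q)).\]
If $d=2$, this is at most $fg(q^2-1)\le q^4/4$. If $d\ge3$, we have $k(\PSL(d,q))<q^d$ by Lemma~\ref{linear}, and $4f(q-1)g\le q^d$ unless $(d,q)=(3,4)$. In that exception $k(\PSL(3,4))=10$ gives $k(Ly)\le180$. So $k(Ly)\le|W|^2/4$ throughout.

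In case (b) with $(d,q)=(2,3)$ we get $k(Ly)\le48$, which suffices for $\ell\ge3$. In case (a) we get $k(Ly)\le f(q-1)$, which suffices unless $\ell=2$ and $q\in\{4,8\}$.

Hence we are left with $\ell=2$ and $(d,q)\in\{(2,3),(1,4),(1,8)\}$. Let $L_1$ be the first projection of $L$, and let $N\times1$ and $1\times N'$ be the kernels of the two projections. Then $y$ interchanges these kernels, and $L/(N\times N')\cong L_1/N$. By Lemma~\ref{basic}(ii),
\begin{equation}\label{twostep}
k(Ly)\le k(N)k(L_1/N).
\end{equation}
If $(d,q)=(2,3)$, then $L_1$ is one of $1$, $C_2$, $C_4$, $Q_8$, $\SL(2,3)$, $\GL(2,3)$. The right-hand side of \eqref{twostep} is then at most $15<81/4$.

If $d=1$, the right-hand side is at most $q-1\le q^2/4$ unless $L_1=\GaL(1,q)$ and $N=\FF_q^\times$. In that situation $L$ is a Frobenius group of order $(q-1)^2f$. For $q=4$ it has $6$ irreducible characters, and for $q=8$ it has $19$. The non-linear characters whose kernel contains $N\times1$ or $1\times N'$ are moved by $y$. There are $2$ and $4$ of them respectively. Thus $k(Ly)\le4$ for $q=4$ and $k(Ly)\le15$ for $q=8$.
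\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The groups $\GL(1,q)$ and $\GL(2,q)$ attain the bound by Lemma~\ref{linear}. For the rest we argue by induction on $|V|$, for all characteristics simultaneously.

Suppose that $V=V_1\oplus V_2$ with non-zero submodules $V_i$. Then $\C_G(V_2)$ acts faithfully and completely reducibly on $V_1$, and so does $G/\C_G(V_2)$ on $V_2$. Hence
\[k(G)\le(|V_1|-1)(|V_2|-1)<|V|-1.\]

Suppose that $G$ is irreducible and primitive. In cases (a) and (b) of Proposition~\ref{primitive} the claim is Proposition~\ref{semilinear}(ii). In case (c) we have $k(G)\le11<15$. In case (d), Proposition~\ref{semilinear}(i) gives $k(G)\le(q-1)q^{d-1}<|V|-1$.

Finally let $G$ be irreducible and imprimitive. Choose a system of imprimitivity $V=W_1\oplus\dots\oplus W_t$ with $t\ge2$ as large as possible. Then $G\le H\wr S_t$, where $H$ is the irreducible primitive group induced on $W:=W_1$ by its stabilizer. We have $|W|\ge3$, since otherwise $G$ permutes a basis and is reducible. Let $K:=G\cap H^t$.

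Let $x\in G$ have the cycles $\Omega_1,\dots,\Omega_r$ on the summands. Let $K_i$ be the subgroup of $K$ which acts trivially on the summands in $\Omega_1\cup\dots\cup\Omega_i$, and put $K_0:=K$. These subgroups are normal in $K\langle x\rangle$. The factor $L_i:=K_{i-1}/K_i$ embeds in $H^{|\Omega_i|}$ with subnormal projections. Let $y\in Kx$. If $|\Omega_i|=1$, then $k(L_iy)\le k(L_i)\le|W|-1$ by induction. Otherwise $k(L_iy)\le(|W|/2)^{|\Omega_i|}$ by Lemma~\ref{cycle}. Now Lemma~\ref{basic}(ii) shows that
\[k(Kx)\le(|W|-1)^{\fix(x)}(|W|/2)^{t-\fix(x)}.\]
By Lemmas~\ref{average} and~\ref{weights}(ii),
\[k(G)\le\frac1{|G|}\sum_{x\in G}2^{t-\fix(x)}k(Kx)\le\frac{|V|}{|G|}\sum_{x\in G}\Bigl(1-\frac1{|W|}\Bigr)^{\fix(x)}.\]
At least $|G|/t$ elements have a fixed point. Therefore $k(G)\le|V|-|W|^{t-1}/t<|V|-1$.
\end{proof}

\begin{Corollary}\label{first}\hfill
\begin{enumerate}[(i)]
\item Let $V\ne0$ be a finite vector space of characteristic $p$. Every subgroup $G\le\GL(V)$ satisfies $k(G/O_p(G))<|V|$. In particular $G$ has fewer than $|V|$ irreducible $p$-Brauer characters.
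\item Every solvable group $G\ne1$ satisfies $k(G/F(G))<|F(G):\Phi(G)|$.
\item A primitive permutation group of affine type and degree $n$ has at most $n^2/2$ classes, and its point stabilizers have fewer than $n$ classes.
\end{enumerate}
\end{Corollary}
\begin{proof}
In (i) the group $G/O_p(G)$ acts faithfully on the direct sum of the composition factors of $V$. In (ii) the group $G/F(G)$ acts faithfully and completely reducibly on $F(G)/\Phi(G)$ by a theorem of Gasch\"utz. We apply Lemma~\ref{basic}(i) to one prime after the other. In (iii), inequality \eqref{fixsum} gives the bound $n+(n-2)n/2$.
\end{proof}

\section{Affine groups}

\begin{proof}[Proof of Theorem~\ref{affine}]
We show $k(GV)\le\frac12c^n|V|$ for $n\ge1$ by induction on $n$. If $V=V_1\oplus V_2$, this follows from Lemma~\ref{basic}(i) applied to the normal subgroup $\C_G(V_2)V_1$. If $G$ permutes $t\ge2$ summands with kernel $K$, then induction gives $k(KV)\le2^{-t}c^n|V|$, while $k(G/K)\le2^{t-1}$. So it suffices to prove $k(GV)\le c_0^n|V|$ for primitive $G$. Here $c_0,c_1,\dots$ denote absolute constants.

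We use the notation of Section~4, so that $n=fd$. The group $F^*(A)$ is a central product of $Z$, of extraspecial groups of orders $r^{1+2a}$ for distinct primes $r$, and of quasisimple groups $S$. Let $d_i\ge2$ be the degrees of the absolutely irreducible modules of these factors which occur in $V$. Then $\prod d_i\le d$, and hence $\sum d_i\le d$. Let $L$ be the product of those $S$ which are quotients of simply connected groups of Lie type in characteristic $p$. Put $N:=ZL\unlhd G$.

We claim that $k(G/N)\le c_1^n$. We have $|G:A|\le f$. The group $A/F^*(A)$ embeds in the product of the groups $\Sp(2a,r)$ and the outer automorphism group of the layer. The contributions to $k(G/N)$ are as follows.
\begin{itemize}
\item An extraspecial factor contributes at most $r^{2a}|\Sp(2a,r)|\le c_2^{d_i}$, where $d_i=r^a$.
\item A factor $S\not\le L$ contributes at most $k(S)|\Out(S)|\le c_2^{d_i}$, by the bounds for projective degrees in \cite[Section~5.3]{KL}.
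\item A factor $S\le L$ has rank at most $d_i$, and it is defined over a field of order at most $q^{d_i}$ (see \cite[Section~5.4]{KL}). It contributes at most $|\Out(S)|\le c_2^{fd_i}$.
\item There are at most $\log_2d$ quasisimple factors. The group permuting them has at most $d$ classes.
\end{itemize}
The claim follows from Lemma~\ref{basic}.

It remains to bound $k(NV)$. The ranks of the factors of $L$ add up to at most $d$. Hence the simply connected cover of $L$ has at most $c_3^d$ classes of maximal tori, and the centralizer of a semisimple element has at most $c_3^d$ unipotent classes (cf.\ \cite{FG,LP}). Every $p'$-element of $N$ is conjugate into one of the abelian $p'$-groups $T$ generated by $Z$ and the image of such a torus. Since $\C_V(g)\le\C_V(g_{p'})$, inequality \eqref{fixsum} gives
\[k(NV)\le c_3^{2d}\max_T\sum_{t\in T}|\C_V(t)|.\]
Write $V=U_1\oplus\dots\oplus U_m$ with irreducible $T$-modules $U_i$. An element of $T$ acts on $U_i$ trivially or without non-zero fixed points. At most $\prod_{i\in I}(|U_i|-1)$ elements act non-trivially on exactly the $U_i$ with $i\in I$. So each subset $I$ contributes at most $|V|$ to the sum, and the sum is at most $2^n|V|$. Now $k(GV)\le k(NV)k(G/N)$ completes the proof.
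\end{proof}

Liebeck and Pyber \cite{LP} proved the following bound with the order of a Sylow $p$-subgroup in place of $|F^*(G)|$.

\begin{Corollary}\label{constrained}
If $F^*(G)$ is a $p$-group of order $p^a$, then $k(G)\le(cp)^a$.
\end{Corollary}
\begin{proof}
Let $Q:=F^*(G)$, and let $V$ be the direct sum of the factors of a chief series of $G$ below $Q$. Then $H:=G/Q$ acts faithfully and completely reducibly on $V$. We count commuting pairs by lifting them through the series. A commuting pair $(x,y)$ has either no commuting lift through a factor $M$, or exactly $|M|^2/|[M,x][M,y]|$ of them. This number depends only on the images of $x$ and $y$ in $H$, and in a split extension lifts always exist. Hence $k(G)\le k(HV)\le c^ap^a$.
\end{proof}

\section{Blocks with constrained fusion systems}

Let $B$ be a $p$-block of $G$ with defect group $D\ne1$ and fusion system $\cF$. Recall that $\cF$ is \emph{constrained} if $\C_D(O_p(\cF))\le O_p(\cF)$. Malle and Robinson \cite{MR} conjectured that $l(B)\le p^s$, where $s$ is the sectional rank of $D$, and proved this for $p$-solvable groups. In the constrained case we obtain bounds which do not involve $D$ at all.

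For the general statement we use Alperin's blockwise weight conjecture, a proof of which is given in the recent preprint \cite{OpenAI}. It asserts that $l(B)$ is the number of conjugacy classes of $B$-weights. The case $Q\unlhd G$ below and all earlier results are independent of it.

\begin{Theorem}\label{blocks}
Suppose that $\cF$ is constrained. Let $Q:=O_p(\cF)$ have order $p^a$, and let $|Q:\Phi(Q)|=p^r$. Then
\[l(B)\le p^r-1\qquad\text{and}\qquad k(B)\le\min\bigl\{(p^r-1)k(Q),\ (cp)^a\bigr\}.\]
\end{Theorem}
\begin{proof}
Let $(Q,b_Q)$ be the $B$-subpair belonging to $Q$, and let $B'$ be the Brauer correspondent of $B$ in $\N_G(Q,b_Q)$. By K\"ulshammer and Puig \cite{KP}, $B'$ is Morita equivalent to a twisted group algebra of a group $L$ with $F^*(L)=Q$ and $L/Q\cong\Out_\cF(Q)$. Hence $l(B')\le k(L/Q)$ and $k(B')\le k(L)\le k(Q)k(L/Q)$. The group $L/Q$ acts faithfully on $Q/\Phi(Q)$, and $O_p(L/Q)=1$. So Corollaries~\ref{first}(i) and~\ref{constrained} give the bounds for $B'$.

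If $Q\unlhd G$, then $B$ and $B'$ are Morita equivalent by the Fong--Reynolds theorem. In general, the weight conjecture implies that $k(B)$ and $l(B)$ are determined by $\cF$ and the K\"ulshammer--Puig classes (see \cite[Proposition~4.5]{KLLS}). The fusion system of $B'$ is $\cF$. For centric $R\ge Q$ we have $\N_G(R,b_R)\le\N_G(Q,b_Q)$, so the classes of $B$ and $B'$ agree on $R$. These classes determine the others by compatibility, since every $\cF$-automorphism of a centric subgroup $R$ extends to $RQ$.
\end{proof}

The bound for $l(B)$ is attained by the principal blocks of $\FF_q\rtimes\GL(1,q)$. The bound for $k(B)$ is smaller than Brauer's bound $|D|$ as soon as $|D:Q|>c^a$.

For an arbitrary block, the weights belonging to a centric radical subgroup $R$ are simple modules of a twisted group algebra of $\Out_\cF(R)$. Corollary~\ref{first}(i) bounds their number, and the weight conjecture gives the following.

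\begin{Corollary}
Every block $B$ of positive defect satisfies
\[l(B)\le\sum_R\bigl(|R:\Phi(R)|-1\bigr),\]
where $R$ runs through representatives for the $\cF$-conjugacy classes of centric radical subgroups of $D$.
\end{Corollary}

\end{document}
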